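\documentclass[a4paper,UKenglish]{lipics-v2021}

\title{Undecidability of Nash equilibria in two-player concurrent games}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\titlerunning{Nash equilibria in two-player concurrent games}
\authorrunning{Claude}
\Copyright{Claude}
\ccsdesc{Theory of computation~Algorithmic game theory}
\keywords{Concurrent games, repeated games, Nash equilibria, undecidability}
\nolinenumbers

\newtheorem*{sketch}{Proof Sketch}
\newcommand{\A}{\mathsf{A}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Dist}{\mathcal{D}}
\newcommand{\Supp}{\mathsf{Supp}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mul}{\mathsf{Mul}}
\newcommand{\Sn}{\mathsf{Snow}}
\newcommand{\low}{\mathsf{low}}
\newcommand{\up}{\mathsf{up}}
\newcommand{\down}{\mathsf{down}}
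\newcommand{\rinf}{r^{\infty}}

\begin{document}
\maketitle

\begin{abstract}
We consider concurrent games on finite graphs, played with randomized strategies. Whether such a game has a Nash equilibrium is known to be 1) undecidable for three players and 2) decidable for zero-sum reachability games. We settle the case in between, that of two players whose goals are not opposite. We give two results.

First, we allow deterministic zero-sum reachability games one extra sink, at which both players lose. We prove that the existence of a Nash equilibrium becomes undecidable. When both players have reachability objectives, it is undecidable whether some equilibrium has prescribed winning probabilities.

Second, we remove the graph. For every rational discount factor, we construct one bimatrix game whose discounted repetition has an undecidable set of equilibrium payoffs. This holds for Nash and for subgame-perfect equilibria, and no algorithm can even approximate these sets in the Hausdorff distance. Both proofs are assembled from small local interactions in which the payoff promised to each player behaves as a counter.
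\end{abstract}

\section{Introduction}
\label{sec:intro}

\subparagraph*{Two-player concurrent games.}
A concurrent game is played on a finite graph by two players, $\A$ and $\B$. Every non-terminal state carries a table, called its local interaction. Player $\A$ picks a row and Player $\B$ a column, at the same time and possibly at random. The chosen cell tells where the play moves. When a terminal state is reached, each player collects a reward. Such games are a basic model for systems whose components act simultaneously and pursue their own goals.

\begin{figure}[h]
\[
\begin{array}{|c|c|}
\hline X & (1,1)\\ \hline (0,0) & (2,-1)\\ \hline
\end{array}
\]
\caption{A local interaction. Three cells end the play with the displayed rewards, that of Player $\A$ coming first. The play goes on through the cell $X$.}
\label{fig:brick}
\end{figure}

Consider Figure~\ref{fig:brick}, and assume that going on through $X$ is worth $1/3$ to Player $\A$ and $2/3$ to Player $\B$. If both choose their first action with probability $3/4$, then each is indifferent between her two actions and expects $1/2$. This computation can be read backwards. If an equilibrium promises payoffs $(u_\A,u_\B)\in(0,1)^2$ at this state, then the payoffs it promises after $X$ are forced: the odds $u_\A/(1-u_\A)$ are halved and the odds $u_\B/(1-u_\B)$ are doubled.

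\subparagraph*{Equilibria and their payoffs.}
A pair of strategies is a \emph{Nash equilibrium} if neither player gains by changing hers alone. Strategies may randomize and may depend on the whole history. Two-player stochastic games always have approximate equilibria~\cite{Vie00}, but exact ones can fail to exist, already in zero-sum reachability games~\cite{Eve57}. This leads to two decision problems. The \emph{existence problem} asks whether a game has a Nash equilibrium. The \emph{constrained existence problem} asks whether it has one in which the payoff of each player lies in a given interval.

Ummels and Wojtczak~\cite{UW11a} proved the constrained problem undecidable for turn-based stochastic games with ten players. Bouyer, Markey and Stan~\cite{BMS14} proved both problems undecidable for deterministic concurrent games with three players. In the other direction, a zero-sum reachability game has an equilibrium exactly when the reachability player has an optimal strategy, and Bordais, Bouyer and Le Roux~\cite{BBL22} showed that this is decidable. To our knowledge, the case of two players has remained open since~\cite{BMS14}. The known reductions employ extra players whose only task is to enforce linear equations between payoffs. With two players, nobody is left for that task.

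\subparagraph*{Our setting.}
We follow the method of~\cite{BBL22}. There, a local interaction is treated as a game form, that is, a table with variables. It is studied alone, through the map that sends the value of the continuing cells to the value of the table. Global statements then follow from local ones, in both directions. A strategy that locally dominates a valuation guarantees it, unless the play can be trapped. An optimal strategy must be locally optimal along every relevant path, and must keep away from the states that have no optimal strategy.

We apply this method to game forms in which the players have separate payoffs. In a mixed equilibrium, the indifference of a player ties her current payoff to her next one by a non-linear equation. Each player can thus enforce the updates of one counter, stored in her own payoff. Our contributions are as follows.
\begin{enumerate}
\item We consider deterministic games with three terminal states $\top$, $\bot$ and $\dagger$. Player $\A$ wants to reach $\top$, and Player $\B$ wants to avoid $\top$ and $\dagger$. Without $\dagger$, these are zero-sum games as in~\cite{BBL22}. With $\dagger$, the existence problem is undecidable (Theorem~\ref{thm:det}). If instead Player $\B$ wants to reach $\bot$, the constrained existence problem is undecidable. Both results hold whether or not the players observe past actions.

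\item We then show that one state is enough if the game is discounted. Fix any rational discount factor. There is a single bimatrix game whose repetition has an undecidable set of Nash equilibrium payoffs, and an undecidable set of subgame-perfect equilibrium payoffs (Theorem~\ref{thm:rep}). Membership is $\Pi^0_1$-complete, and neither set can be approximated by an algorithm. The model is the textbook one: past actions are observed, and there is no public randomization device.
\end{enumerate}

\subparagraph*{Related work.}
The closest work is~\cite{BMS14}. Storing a counter in an expected payoff goes back to~\cite{UW11a}. Using a game without equilibria to turn a payoff constraint into an existence question is an idea of~\cite{UW11b,BMS14}. For pure strategies in turn-based stochastic games, undecidability is known with five players~\cite{DKMTW15}. Recent algorithms for concurrent stopping games replace Nash equilibria by approximate ones~\cite{BHT26}. Our second result shows that some relaxation of this kind is necessary even with two players.

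For discounted repeated games, the description of equilibria by promised payoffs is due to Abreu, Pearce and Stacchetti~\cite{APS90}. With pure strategies and public randomization, it underlies the algorithms of~\cite{JYC03,AS14}. Berg and Schoenmakers~\cite{BS17} develop it for mixed strategies without public randomization, which is our model. That each player's payoff can be steered separately by the mixing of her opponent is familiar from~\cite{EV02}. With long-run average payoffs, an equilibrium of a two-player repeated game can be found in polynomial time~\cite{LS05}. The non-computability results of Nachbar and Zame~\cite{NZ96} concern best responses to strategies given by programs, whereas our input is only a finite table and a vector. Finally, we borrow the two-phase punishment of Abreu~\cite{Abr86}, and the simulation of machines by piecewise maps of the plane~\cite{KCG94}.

\section{Preliminaries}
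\label{sec:prelim}

For a finite set $S$, we write $\Dist(S)$ for the set of probability distributions on $S$, and $\Supp(x)$ for the support of $x\in\Dist(S)$. The letter $i$ stands for one of the players and $j$ for the other. A payoff vector is written $u=(u_\A,u_\B)$. The \emph{odds} of $t\in(0,1)$ are $z(t):=t/(1-t)$. The map $z$ is an increasing bijection from $(0,1)$ to $(0,\infty)$.

A \emph{two-counter machine} $\M$ has locations $1,\dots,m$ with $m\geq2$, and two counters $n_\A,n_\B\in\N$. It halts at location $m$. Every other location carries an instruction of one of two kinds:
\begin{itemize}
\item $\mathsf{inc}(i,\ell')$: add $1$ to $n_i$ and go to $\ell'$;
\item $\mathsf{test}(i,\ell',\ell'')$: if $n_i=0$, go to $\ell'$; otherwise subtract $1$ from $n_i$ and go to $\ell''$.
\end{itemize}
A configuration is a triple $(\ell,n_\A,n_\B)$.

\begin{theorem}[\cite{Min67}]
\label{thm:minsky}
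It is undecidable whether a given two-counter machine halts from $(1,0,0)$. Moreover, there is one machine for which the set of $n\in\N$ such that it halts from $(1,n,0)$ is $\Sigma^0_1$-complete.
\end{theorem}

\section{Game Forms}
\label{sec:forms}

We start with the one-shot objects from which our games are built.

\begin{definition}[Bimatrix game and game form]
A \emph{bimatrix game} is a map $w:A\times B\to\R^2$, where $A$ and $B$ are finite non-empty sets of actions. It is extended bilinearly to $\Dist(A)\times\Dist(B)$. A pair $(x,y)$ is an \emph{equilibrium} of $w$, with \emph{payoff} $w(x,y)$, if $w_\A(a,y)\leq w_\A(x,y)$ and $w_\B(x,b)\leq w_\B(x,y)$ for all $a\in A$ and $b\in B$.

A \emph{game form} $\F$ is a table whose cells hold vectors of $\Q^2$ or variables. Substituting vectors $v$ for the variables gives a bimatrix game $\F^v$.
\end{definition}

In an equilibrium, every action in the support of a player yields exactly her payoff. We use this fact constantly.

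Our main game form generalizes Figure~\ref{fig:brick}. It has an optional third row, which tests the payoff of the row player. For $\mu\neq1$, let $D(\mu):=1/(1-\mu)$.

\begin{definition}[Multipliers]
\label{def:mul}
Let $i$ be a player, $\mu\in\{1/4,1/2\}$ and $\nu\in\{2,4\}$. In the table below, Player $i$ chooses the row and her reward is written first.
\[
\begin{array}{|c|c|}
\hline X & (1,1)\\ \hline (0,0) & (D(\mu),D(\nu))\\ \hline (g_1,0) & (g_2,1)\\ \hline
\end{array}
\]
The \emph{multiplier} $\Mul_i(\mu,\nu)$ consists of the first two rows. The \emph{guarded} multipliers have all three rows:
\begin{itemize}
\item $\Mul_i^{\geq}(\mu,\nu)$ has $g_1=g_2=3/5$. A vector $u$ \emph{passes its guard} if $u_i\geq3/5$.
\item $\Mul_i^{\leq}(\mu,\nu)$ has $g_1=-3/5$ and $g_2=2D(\mu)-3/5$. A vector $u$ \emph{passes its guard} if $u_i\leq3/5$.
\end{itemize}
By convention, every vector passes the guard of an unguarded multiplier.
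\end{definition}

The next lemma describes how the payoff of a multiplier depends on the value of $X$. It plays the role of the local maps of~\cite{BBL22}.

\begin{lemma}[Proof~\ref{proof:mul}]
\label{lem:mul}
Let $\F$ be a multiplier with parameters $i,\mu,\nu$. Let $u\in(0,1)^2$, with $u_i\neq3/5$ if $\F$ is guarded, and let $v\in\R^2$. Then $\F^v$ has an equilibrium with payoff $u$ if and only if $u$ passes the guard, $v\in(0,1)^2$, and
\[
z(v_i)=\mu\cdot z(u_i),\qquad z(v_j)=\nu\cdot z(u_j).
\]
In that case, the equilibrium with payoff $u$ is unique. It selects the cell $X$ with positive probability, and the second column with probability at least $u_i/2$.
\end{lemma}

We also need a way to branch that does not let the players average two continuations.

\begin{definition}[Switch]
The \emph{switch} is the game form with actions $1,2$ for both players, in which the cell $(k,k)$ holds a variable $X_k$ and the other two cells hold $(-4,-4)$.
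\end{definition}

\begin{lemma}[Proof~\ref{proof:switch}]
\label{lem:switch}
Give $X_1,X_2$ values $v^1,v^2\in\R^2$ with $v^1_\A,v^2_\A\leq4$, and let $u\in(0,1)^2$. The equilibria of the switch with payoff $u$ are exactly the pure pairs $(k,k)$ such that $v^k=u$.
\end{lemma}

Note that all the constants in multipliers and in the switch lie in $[-4,4]$.

\section{Concurrent stochastic games}
\label{sec:games}

We now fix the model of games on graphs, and the notions of equilibrium.

\begin{definition}[Concurrent game]
A \emph{game} has a finite set $Q$ of states, some of which are \emph{terminal}. A non-terminal state $q$ has finite non-empty action sets $A_q,B_q$, and a rational distribution $\delta(q,a,b)\in\Dist(Q)$ for each $(a,b)\in A_q\times B_q$. A play stops when it reaches a terminal state $t$, and then pays the \emph{reward} $r(t)\in\Q^2$. A play that never stops pays a fixed vector $\rinf\in\Q^2$. The game is \emph{deterministic} if each $\delta(q,a,b)$ is concentrated on one state.
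\end{definition}

There are two common conventions on what the players see. With \emph{hidden actions}, as in~\cite{BBL22}, a history is the sequence of states visited so far. With \emph{visible actions}, it also records the pairs of actions played. Unless we say otherwise, our statements hold under both conventions.

\begin{definition}[Strategies and equilibria]
A \emph{strategy} of a player maps each history that ends in a non-terminal state to a distribution over her actions there. A \emph{profile} $s=(s_\A,s_\B)$ and an initial state determine an expected payoff vector. The profile is a \emph{Nash equilibrium} from $q$ if no player can increase her expected payoff from $q$ by changing only her own strategy.

For a history $h$, the \emph{residual} $s^h$ is the profile that starts from the last state of $h$ and plays as $s$ does after $h$. The profile $s$ is \emph{subgame perfect} if all its residuals are Nash equilibria.

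Finally, $\low_i(q)$ is the infimum over $s_j$ of the supremum over $s_i$ of the expected payoff of Player $i$ from $q$.
\end{definition}

\smallskip\noindent\textbf{Boolean games.}
A game is \emph{Boolean} if its only terminal states are $\top$, $\bot$ and $\dagger$, with rewards $(1,0)$, $(0,1)$ and $(0,0)$. In a \emph{reachability--safety game} we have $\rinf=(0,1)$: Player $\A$ wins if $\top$ is reached, and Player $\B$ wins if neither $\top$ nor $\dagger$ is reached. In a \emph{reachability--reachability game} we have $\rinf=(0,0)$: Player $\A$ wins if $\top$ is reached, and Player $\B$ wins if $\bot$ is reached.

\smallskip\noindent\textbf{Repeated games.}
Let $g$ be a rational bimatrix game and let $\lambda\in(0,1)$ be rational. In the \emph{repeated game} $g^\lambda$, the players play $g$ in rounds $0,1,2,\dots$ and observe all past actions. The payoff is the expectation of $\sum_{t\geq0}\lambda^t g(a_t,b_t)$.

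This is a game in the above sense, with visible actions and a single non-terminal state. After $(a,b)$, the play stays in that state with probability $\lambda$. Otherwise it stops, with reward $g(a,b)/(1-\lambda)$.

\section{Crucial proposition}
\label{sec:crucial}

We need to pass between equilibria of a game and equilibria of its local interactions. The two statements below adapt to two payoffs the necessary and the sufficient local conditions for optimality in~\cite{BBL22}. For discounted games, they amount to the recursive principle of~\cite{APS90}. Their proofs are routine, and the work will lie in designing the games to which we apply them.

The first one says that an equilibrium is a local equilibrium wherever it leads with positive probability.

\begin{proposition}[Proof~\ref{proof:necessary}]
\label{prop:necessary}
Let $s$ be a Nash equilibrium from a non-terminal state $q$, with payoff $u$ and first mixed actions $(x,y)$. Let $w(a,b)$ be the expected payoff vector when $(a,b)$ is played first and $s$ is followed afterwards. Then:
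\begin{enumerate}
\item $(x,y)$ is an equilibrium of $w$, with payoff $u$;
\item for every history $h$ of positive probability under $s$, the residual $s^h$ is a Nash equilibrium;
\item for all $a\in A_q$, we have $u_\A\geq\sum_{b,q'}y(b)\,\delta(q,a,b)(q')\,\low_\A(q')$, and symmetrically for Player $\B$.
\end{enumerate}
\end{proposition}

For the converse, fix a profile $s$ and a state $q$. Let $H$ be the smallest set of histories that contains $q$ and is closed under the steps in which at least one player uses an action in the support of her strategy.

\begin{definition}[Profile locally enforcing a valuation]
A \emph{valuation} is a bounded map $v:H\to\R^2$ such that $v(h)=r(t)$ whenever $h$ ends in a terminal state $t$. The profile $s$ \emph{locally enforces} $v$ if the following holds for every other $h\in H$ and each player $i$. Against $s_j(h)$, every action of Player $i$ gives $v_i$ an expected value of at most $v_i(h)$ at the next history, with equality for the actions in $\Supp(s_i(h))$.
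\end{definition}

As in the zero-sum case, this is not enough by itself, because a promise could be postponed forever. It is enough when the play cannot be trapped.

\begin{proposition}[Proof~\ref{proof:sufficient}]
\label{prop:sufficient}
Assume that $s$ locally enforces a valuation $v$. Assume also that the play from $q$ stops almost surely whenever at least one player follows $s$. Then $s$ is a Nash equilibrium from $q$, with payoff $v(q)$.
\end{proposition}

\section{Equilibria in deterministic games}
\label{sec:det}

This section proves our first theorem in three steps. We simulate a machine using rational rewards. We then remove the constraint on the payoffs. Finally, we make the game Boolean.

A game form is placed at a state in the obvious way. A constant cell leads to a terminal state with that reward, and a variable cell leads to a state that we specify.

\begin{definition}[Game of a machine]
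\label{def:GM}
The deterministic game $\G_\M$ has a state $q_\ell$ for each location $\ell$ of $\M$. The state $q_m$ is terminal, with reward $(0,0)$. The other states are as follows, where each arrow shows where a variable cell leads.
\begin{itemize}
\item If $\ell$ carries $\mathsf{inc}(i,\ell')$, then $q_\ell$ is the first state of the chain
\[
\Mul_j(\tfrac12,4)\ \to\ \Mul_i(\tfrac12,2)\ \to\ q_{\ell'}.
\]
\item If $\ell$ carries $\mathsf{test}(i,\ell',\ell'')$, then $q_\ell$ carries the switch, and
\begin{align*}
X_1&\ \to\ \Mul^{\leq}_i(\tfrac12,2)\ \to\ \Mul_j(\tfrac12,2)\ \to\ q_{\ell'},\\
X_2&\ \to\ \Mul^{\geq}_i(\tfrac14,2)\ \to\ \Mul_j(\tfrac12,2)\ \to\ q_{\ell''}.
\end{align*}
\end{itemize}
\end{definition}

By Lemma~\ref{lem:mul}, the three chains multiply the odds of Player $i$ by $2$, $1$ and $1/2$ respectively. They leave the odds of Player $j$ unchanged.

\begin{lemma}[Proof~\ref{proof:simulation}]
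\label{lem:simulation}
Let $\rinf$ be any vector with $\rinf_\A\leq4$. If $\M$ does not halt from $(1,0,0)$, then $\G_\M$ has a Nash equilibrium from $q_1$ with payoff $(1/2,1/2)$. If $\M$ halts from $(1,0,0)$, then no Nash equilibrium from $q_1$ has its payoff in $[4/9,5/9]^2$.
\end{lemma}
\begin{sketch}
The counter value $n_i$ is represented by odds close to $2^{n_i}$. Along an equilibrium, Proposition~\ref{prop:necessary} and the lemmas of Section~\ref{sec:forms} force the promised payoffs to follow the run of $\M$. A wrong branch of a switch fails its guard, and no promise can be kept at $q_m$. Conversely, an infinite run defines a valuation and a profile that locally enforces it. Each player ends the play with probability at least $1/6$ per instruction, so Proposition~\ref{prop:sufficient} applies.
\end{sketch}

\smallskip\noindent\textbf{Removing the constraint.}
In~\cite{BBL22}, an action is risky if it may lead to a state from which there is no optimal strategy. Here, a state without equilibria can never be visited in an equilibrium, yet a player may still deviate to it. An action that leads to such a state therefore imposes an inequality without ever being played. We use the classical snowball game~\cite{Eve57}, with shifted rewards.

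\begin{definition}[Snowball states]
For $r\in\Q^2$, the state $\Sn(r)$ has actions $1,2$ for both players. The cell $(1,1)$ loops back to $\Sn(r)$. The cells $(1,2)$ and $(2,1)$ stop with reward $r$. The cell $(2,2)$ stops with reward $r+(-1,1)$.
\end{definition}

We say that $\rinf$ is \emph{extreme} in a game if $\rinf_\A$ is smaller than every reward of Player $\A$, and $\rinf_\B$ is larger than every reward of Player $\B$.

\begin{lemma}[Proof~\ref{proof:snow}]
\label{lem:snow}
If $\rinf$ is extreme, then there is no Nash equilibrium from $\Sn(r)$. Moreover, $\low_i(\Sn(r))\geq r_i$ for both players. Against an opponent who always plays uniformly, Player $i$ gets at most $r_i+1/2$ from $\Sn(r)$.
\end{lemma}

\begin{definition}[Entry state]
\label{def:entry}
The game $\G'_\M$ extends $\G_\M$ with a state $q_{\mathsf{in}}$, where each player has the actions $1,2,+,-$. On $\{1,2\}^2$, the local interaction is
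\[
\begin{array}{|c|c|}
\hline q_1 & (11/2,-9/2)\\ \hline (11/2,-9/2) & (1/2,1/2)\\ \hline
\end{array}
\]
with Player $\A$ choosing the row. For $k\in\{1,2\}$, let $t_i(k)$ be the reward of Player $i$ when she plays $2$ against $k$. If she plays $\pm$ against $k$, the play moves to $\Sn(r)$, where
\[
r_i=t_i(k)-1\pm200\cdot(-1)^{k+1},\qquad r_j=0 .
\]
If both players choose in $\{+,-\}$, the play moves to $\Sn(0,0)$.
\end{definition}

\begin{lemma}[Proof~\ref{proof:entry}]
\label{lem:entry}
If $\rinf$ is extreme in $\G'_\M$, then there is a Nash equilibrium from $q_{\mathsf{in}}$ if and only if $\M$ does not halt from $(1,0,0)$.
\end{lemma}
\begin{sketch}
The actions $+$ and $-$ are never played in an equilibrium, and what remains forces both players to mix. The mere availability of $+$ and $-$ forces the mixing probabilities to be close to $1/2$. By indifference, the payoff promised at $q_1$ is then close to $(1/2,1/2)$, and Lemma~\ref{lem:simulation} applies.
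\end{sketch}

\smallskip\noindent\textbf{Boolean rewards.}
It remains to replace rational rewards by small deterministic games.

\begin{lemma}[Proof~\ref{proof:boolean}]
\label{lem:boolean}
Consider a deterministic game whose terminal rewards lie in $[2/5,9/20]^2$. One can compute a deterministic Boolean game that has the same vector $\rinf$, contains the non-terminal states of the given game, and has the same Nash equilibrium payoffs from each of them.
\end{lemma}

The three steps together give the result of this section.

\begin{theorem}[Proof~\ref{proof:det}]
\label{thm:det}
The following problems are undecidable for deterministic two-player games, with hidden or with visible actions.
\begin{enumerate}
\item Given a reachability--safety game and an initial state, is there a Nash equilibrium?
\item Given a reachability--reachability game, an initial state and a rational rectangle, is there a Nash equilibrium whose payoff lies in the rectangle?
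\end{enumerate}
The second problem stays undecidable when the rectangle is a single point.
\end{theorem}

In~\cite{BMS14}, infinite plays pay $0$ to everybody. Subtracting $1$ from all payoffs of Player $\B$ in item~1 gives that setting, with rewards in $\{-1,0,1\}$. Thus both the existence problem and the constrained existence problem of~\cite{BMS14} are undecidable for two players.

\section{Equilibria in repeated games}
\label{sec:rep}

The previous construction uses the graph for two purposes: to remember the location of the machine, and to make some cells terminal. A repeated game offers neither. We will store the location in the promised payoffs as well. We will make a cell behave as a terminal one by adding an action that is exactly as tempting as the best possible continuation.

Fix a rational $\lambda\in(0,1)$. We first describe the maps of the plane that a repeated game can enforce.

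\begin{definition}[Rule system]
A \emph{rule system} consists of a rational $L$ and a finite non-empty set $K$ of rules. Each rule $k$ has three vectors $d^k,e^k,f^k\in\Q^2$. The squares $R_k:=d^k+[0,4]^2$ must be pairwise disjoint and contained in $(0,L)^2$.

The \emph{positions} of a point $u\in R_k$ are $\tau_i:=(u_i-d^k_i)/4$. The point is \emph{central} if both positions lie in $[1/4,3/4]$. Its \emph{successor} $F(u)$ is then given by
\[
F(u)_i:=e^k_i+f^k_i/\tau_i .
\]
\end{definition}

\begin{definition}[Bimatrix game of a rule system]
\label{def:stage}
Choose a rational $P$ such that $(1-\lambda)P>L+|e^k_i|+|f^k_i|$ for all $k$ and $i$. Both players have the actions $\alpha_k,\beta_k,\gamma_k$ for $k\in K$, and two more actions $\up$ and $\down$.

The payoff $g_i$ of Player $i$ is as follows. Her own action indexes the row, and $d,e,f$ stand for $d^k_i,e^k_i,f^k_i$.
\[
\begin{array}{c|ccc}
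 & \alpha_k & \beta_k & \text{any other action}\\ \hline
\alpha_k & d+4-\lambda(e+f) & d-\lambda f-\lambda P & 0\\
\beta_k & d+4-\lambda P & d-\lambda P & -1-\lambda P\\
\gamma_k & d+4 & d & 0
\end{array}
\]
The action $\down$ pays her $-\lambda P$ against every action. The action $\up$ pays her $(1-\lambda)P$ against $\up$, pays $L$ against every $\alpha_k$ and $\gamma_k$, and pays $-3L$ against every $\beta_k$ and against $\down$.
\end{definition}

The largest payoff of each player in $g$ is $(1-\lambda)P$, and it occurs only at $(\up,\up)$. So no profile of $g^\lambda$ gives a player more than $P$, and a profile that gives $P$ to one player gives $P$ to both.

The block $\{\alpha_k,\beta_k\}^2$ is meant to act as a game form with one variable cell. Suppose that the play from the next round on is worth $v$ after $(\alpha_k,\alpha_k)$, and $(P,P)$ after the other three cells of the block. If Player $j$ plays $\alpha_k$ with probability $\tau$ and $\beta_k$ with probability $1-\tau$, then for Player $i$
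\begin{equation}
\label{eq:block}
\beta_k\ \text{yields}\ d+4\tau,\qquad
\alpha_k\ \text{yields}\ d+4\tau+\lambda\bigl(\tau(v_i-e)-f\bigr).
\end{equation}
For $\tau>0$, she is indifferent exactly when $v_i=e+f/\tau$. The other actions force every relevant equilibrium to have this shape.

\begin{lemma}[Proof~\ref{proof:sound}]
\label{lem:sound}
Let $u\in(0,L)^2$ be a Nash equilibrium payoff of $g^\lambda$. Then $u$ lies in one of the squares $R_k$. If $u$ is central, then $F(u)$ is also a Nash equilibrium payoff of $g^\lambda$.
\end{lemma}
\begin{sketch}
Each player must use some action $\beta_k$, since otherwise her opponent would get at least $L$ from $\up$. The action $\beta_k$ is as good as $\gamma_k$ only if the opponent stays in the block of $k$, and only if it is followed by the largest possible payoff $P$. So both players stay in one block, three of its cells are followed by $(P,P)$, and \eqref{eq:block} determines what follows the fourth.
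\end{sketch}

\begin{lemma}[Proof~\ref{proof:complete}]
\label{lem:complete}
Let $u^0,u^1,\dots$ be an infinite sequence of central points with $u^{t+1}=F(u^t)$ for all $t$. Then $u^0$ is a subgame-perfect equilibrium payoff of $g^\lambda$.
\end{lemma}

It remains to program a rule system. Applying two rules in a row inverts each position twice, so it can realize an affine map on each coordinate. We represent the configuration $(\ell,n_\A,n_\B)$ by the rectangle
\[
C(\ell,n_\A,n_\B):=\bigl\{u\in\R^2 \mid u_i\in10\ell+6^{-n_i}\cdot[4,6]\ \text{for both players } i\bigr\}.
\]

\begin{lemma}[Proof~\ref{proof:rules}]
\label{lem:rules}
From a machine $\M$, one can compute a rule system with the following properties. Let $c$ be a configuration and let $u\in C(c)$. Then $u\in(0,L)^2$. If $c$ is halting, then $u$ lies in no square. Otherwise, $u$ and $F(u)$ are central and $F(F(u))\in C(c')$, where $c'$ is the configuration that follows $c$.
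\end{lemma}

Applying this to a universal machine gives the result of this section.

\begin{theorem}[Proof~\ref{proof:rep}]
\label{thm:rep}
For every rational $\lambda\in(0,1)$, there is a bimatrix game $g$ with integer payoffs that has the following properties. Let $E$ be either the set of Nash equilibrium payoffs of $g^\lambda$, or its set of subgame-perfect equilibrium payoffs.
\begin{enumerate}
\item Deciding whether a given vector $u\in\Q^2$ belongs to $E$ is $\Pi^0_1$-complete.
\item There is no algorithm that, given a rational $\varepsilon>0$, outputs a finite subset of $\Q^2$ within Hausdorff distance $\varepsilon$ of $E$.
\end{enumerate}
\end{theorem}

\smallskip\noindent\textbf{Stopping games.}
View $g^\lambda$ as a game with one non-terminal state, and rescale its rewards into $[0,1]$. Then replace each terminal state by a lottery with the same expectation over four sinks, whose rewards are the vectors of $\{0,1\}^2$. The result is a two-player game with reachability objectives that stops with probability $1-\lambda$ in every round, and Theorem~\ref{thm:rep} holds for it. For hidden actions, it suffices to take one copy of the non-terminal state for each pair of actions, recording the pair just played.

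\section{Future Work}
\label{sec:future}

We have shown that two players suffice for the undecidability of Nash equilibria in concurrent games, and that one state suffices for the constrained problem under discounting. Our gadgets need simultaneous moves and randomization. They say nothing about two-player turn-based games, or about pure strategies.

We also leave open the unconstrained existence problem when both players have reachability objectives, since our snowball states need one player who prefers infinite plays. For repeated games, it would be interesting to know whether Theorem~\ref{thm:rep} survives public randomization, and whether one can decide if the best equilibrium payoff of a player reaches a given threshold.

\appendix

\section{Complements on Section~\ref{sec:forms}}

\subsection{Proof of Lemma~\ref{lem:mul}}
\label{proof:mul}
\begin{proof}
Write $D:=D(\mu)\in\{4/3,2\}$ and $D':=D(\nu)\in\{-1,-1/3\}$. Consider an equilibrium of $\F^v$ with payoff $u$, in which Player $i$ plays $x$ on the rows and Player $j$ plays $y$ on the columns.

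If $x(2)=0$, then column $2$ yields $1>u_j$, which is impossible. So row $2$ is in the support, and $u_i=D\,y(2)$. Since $0<u_i<1<D$, both columns are in the support, and $y(2)=u_i/D\geq u_i/2$.

Suppose that $\F$ is guarded. Row $3$ yields $3/5$ for the guard $\geq$, and $2D\,y(2)-3/5=2u_i-3/5$ for the guard $\leq$. In both cases, this is at most $u_i$ exactly when $u$ passes the guard. Hence $u$ passes the guard. Since $u_i\neq3/5$, row $3$ yields strictly less than $u_i$, so $x(3)=0$.

Column $2$ now gives $u_j=x(1)+D'(1-x(1))$. Therefore
\begin{equation}
\label{eq:mix}
x(1)=\frac{u_j-D'}{1-D'}\in(0,1),\qquad y(1)=1-\frac{u_i}{D}\in(0,1).
\end{equation}
Thus $(x,y)$ is determined by $u$, and it selects $X$ with positive probability. Row $1$ and column $1$ are in the supports, so
\begin{equation}
\label{eq:indiff}
u_i=y(1)\,v_i+y(2),\qquad u_j=x(1)\,v_j .
\end{equation}
Given \eqref{eq:mix}, these two equations are equivalent to
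\[
v_i=\frac{(D-1)\,u_i}{D-u_i},\qquad v_j=\frac{(D'-1)\,u_j}{D'-u_j}.
\]
We then have $1-v_i=D(1-u_i)/(D-u_i)$ and $1-v_j=D'(1-u_j)/(D'-u_j)$. Since $D>1$ and $D'<0$, all four of $v_i$, $v_j$, $1-v_i$, $1-v_j$ are positive. Finally, $(D-1)/D=\mu$ and $(D'-1)/D'=\nu$. As $z$ is a bijection, \eqref{eq:indiff} is therefore equivalent to: $v\in(0,1)^2$, $z(v_i)=\mu z(u_i)$ and $z(v_j)=\nu z(u_j)$.

Conversely, assume these relations, and assume that $u$ passes the guard. Define $(x,y)$ by \eqref{eq:mix}, with $x$ supported on the first two rows. Both of these rows yield $u_i$, and both columns yield $u_j$. Row $3$, if present, yields at most $u_i$. So $(x,y)$ is an equilibrium with payoff $u$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:switch}}
\label{proof:switch}
\begin{proof}
A pure pair $(k,k)$ with $v^k=u$ is an equilibrium, since a deviation yields $-4$.

Conversely, let $(x,y)$ be an equilibrium with payoff $u$. Suppose that Player $\A$ uses both rows. Row $1$ gives $u_\A\leq4y(1)-4y(2)$, and row $2$ gives $u_\A\leq4y(2)-4y(1)$. Adding these gives $u_\A\leq0$, a contradiction. So she plays a single row $k$. The column other than $k$ then yields $-4<u_\B$, so it is not played. Hence the pair is $(k,k)$ and $v^k=u$.
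\end{proof}

\section{Complements on Section~\ref{sec:crucial}}

\subsection{Proof of Proposition~\ref{prop:necessary}}
\label{proof:necessary}
\begin{proof}
For item~1, we have $u=w(x,y)$ by the definition of $w$. If Player $\A$ changes only her first move to $a$, she gets $w_\A(a,y)$. This is at most $u_\A$. The same holds for Player $\B$.

For item~2, suppose that a player gains $\varepsilon>0$ by some deviation from $s^h$. She can follow $s$, and switch to that deviation if $h$ occurs. She then gains $\varepsilon$ times the probability of $h$, a contradiction.

For item~3, let $\varepsilon>0$. Player $\A$ can play $a$ first. After each possible first step, ending in a state $q'$, she can use a reply to the residual strategy of Player $\B$ that gives her at least $\low_\A(q')-\varepsilon$. This deviation yields at least the stated sum minus $\varepsilon$.

All these deviations depend only on the history, so they are available under both conventions.
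\end{proof}

\subsection{Proof of Proposition~\ref{prop:sufficient}}
\label{proof:sufficient}
\begin{proof}
Let Player $j$ follow $s_j$, and let Player $i$ use any strategy. Let $h_t$ be the history after $t$ steps, kept constant once the play has stopped. Almost surely, all $h_t$ belong to $H$. By local enforcement, $v_i(h_t)$ is a bounded supermartingale, and it is a martingale if Player $i$ follows $s_i$.

The play stops almost surely, so $v_i(h_t)$ converges almost surely to the reward of Player $i$. By bounded convergence, her expected payoff is at most $v_i(q)$, with equality if she follows $s_i$.
\end{proof}

\section{Complements on Section~\ref{sec:det}}

\subsection{Proof of Lemma~\ref{lem:simulation}}
\label{proof:simulation}
\begin{proof}
\emph{The machine halts.} Say that $u$ \emph{encodes} $(n_\A,n_\B)$ if $u\in(0,1)^2$ and $z(u_i)\in2^{n_i}\cdot[4/5,5/4]$ for both players. The vectors that encode $(0,0)$ are exactly those of $[4/9,5/9]^2$. Since $z(3/5)=3/2$ lies strictly between $5/4$ and $8/5$, an encoding vector satisfies
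\begin{equation}
\label{eq:test}
u_i<3/5\ \text{ if } n_i=0,\qquad u_i>3/5\ \text{ if } n_i>0 .
\end{equation}

Call a configuration $(\ell,n_\A,n_\B)$ \emph{realized} if some Nash equilibrium from $q_\ell$ has a payoff that encodes $(n_\A,n_\B)$. A halting configuration is not realized, because the only payoff from $q_m$ is $(0,0)$. We show that the successor of a realized configuration is realized. It follows that $(1,0,0)$ is not realized if $\M$ halts from it.

Consider a Nash equilibrium, with payoff $u\in(0,1)^2$, from a state that carries a game form $\F$. The bimatrix game $w$ of Proposition~\ref{prop:necessary} is $\F^v$, where $v$ gives each variable the payoff of the corresponding residual. These payoffs are at most $4$ for Player $\A$, because her rewards and $\rinf_\A$ are.
\begin{itemize}
\item If $\F$ is the switch, Lemma~\ref{lem:switch} and Proposition~\ref{prop:necessary} give a Nash equilibrium with the same payoff $u$ from one of the two next states.
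\item If $\F$ is a multiplier, with $u_i\neq3/5$ when it is guarded, Lemma~\ref{lem:mul} and Proposition~\ref{prop:necessary} show that $u$ passes the guard. They also give a Nash equilibrium from the next state, whose payoff lies in $(0,1)^2$ and has its odds multiplied by $\mu$ and $\nu$.
\end{itemize}

Now let $(\ell,n_\A,n_\B)$ be realized. If $\ell$ carries $\mathsf{inc}(i,\ell')$, we apply the second item twice. The odds of Player $i$ are multiplied by $4\cdot\frac12=2$, and those of Player $j$ by $\frac12\cdot2=1$.

If $\ell$ carries $\mathsf{test}(i,\ell',\ell'')$, the first item gives an equilibrium with the same payoff from one of the two guarded multipliers. By \eqref{eq:test} we have $u_i\neq3/5$, so the guard is passed. By \eqref{eq:test} again, the branch is $X_1$ if $n_i=0$ and $X_2$ otherwise. The odds of Player $i$ are then multiplied by $\frac12\cdot2=1$ or by $\frac14\cdot2=\frac12$, respectively. Those of Player $j$ are multiplied by $2\cdot\frac12=1$.

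In all cases, the next configuration is realized.

\emph{The machine does not halt.} The run of $\M$ defines an infinite sequence $p_0=q_1,p_1,p_2,\dots$ of non-terminal states. It goes through the chain of each executed instruction, and at a switch it takes $X_1$ exactly when the tested counter is zero.

Let $u^0:=(1/2,1/2)$. If $p_t$ carries the switch, let $u^{t+1}:=u^t$. If $p_t$ carries a multiplier, obtain $u^{t+1}$ by multiplying the odds of $u^t$ as in Lemma~\ref{lem:mul}. At the start of each instruction we have $z(u^t_i)=2^{n_i}$ for both players. By \eqref{eq:test}, each guard along the sequence is therefore passed strictly. Inspecting the three chains shows that all odds are at least $1/2$, so $u^t_i\geq1/3$ for all $t$ and $i$.

Define a profile $s$ as follows. After the history that goes through $p_0,\dots,p_t$, the players use the local equilibrium with payoff $u^t$ in which the variable leading to $p_{t+1}$ has value $u^{t+1}$. At a multiplier it is given by Lemma~\ref{lem:mul}. At a switch it is the corresponding pure pair. Elsewhere, $s$ is arbitrary.

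If at least one player uses an action in her support, the play either moves from $p_t$ to $p_{t+1}$ or stops. So the non-terminal histories of $H$ are exactly those that follow the sequence. The profile $s$ locally enforces the valuation that assigns $u^t$ to the history ending at step $t$ of the sequence.

Every chain contains one multiplier whose columns are chosen by Player $\A$, and one whose columns are chosen by Player $\B$. There, the column player picks column $2$ with probability at least $1/6$, and this stops the play. So the play stops almost surely as soon as one player follows $s$. By Proposition~\ref{prop:sufficient}, $s$ is a Nash equilibrium with payoff $(1/2,1/2)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:snow}}
\label{proof:snow}
\begin{proof}
Suppose that Player $\A$ plays row $2$ with probability $\varepsilon\in(0,1)$ in every round. Then the play stops almost surely. Column $2$ stops the play, so it is used at most once, and the cell $(2,2)$ occurs with probability at most $\varepsilon$. Hence Player $\A$ gets at least $r_\A-\varepsilon$ and Player $\B$ at most $r_\B+\varepsilon$.

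Letting $\varepsilon$ tend to $0$ gives $\low_\A(\Sn(r))\geq r_\A$. Taking $\varepsilon=1/2$ gives the upper bound for Player $\B$. Since $\rinf$ is extreme, every play gives at most $r_\A$ to Player $\A$ and at least $r_\B$ to Player $\B$. This gives the other two bounds.

Suppose now that $s$ is a Nash equilibrium from $\Sn(r)$, with payoff $u$. Then $u_\A\geq r_\A$, so the play stops almost surely with reward $r$. Hence $u_\B=r_\B$.

Consider the histories along which $(1,1)$ has always been played. If Player $\A$ plays row $1$ surely at all of them, then Player $\B$ gets $\rinf_\B>r_\B$ by always playing column $1$. Otherwise, take the first one at which row $2$ has a positive probability $p$. Player $\B$ can play column $1$ until then, and column $2$ there. She gets $r_\B+p$. In both cases she has a profitable deviation, a contradiction.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:entry}}
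\label{proof:entry}
\begin{proof}
Suppose that Player $j$ plays $1$ with probability $p$ and $2$ with probability $1-p$ at $q_{\mathsf{in}}$. Let $T_i(p):=p\,t_i(1)+(1-p)\,t_i(2)$ be what Player $i$ gets from action $2$. If she plays $\pm$, the play moves to a state $\Sn(r)$, and the expectation of $r_i$ is
\begin{equation}
\label{eq:pm}
T_i(p)-1\pm200\,(2p-1).
\end{equation}

\emph{Assume that $\M$ does not halt.} Let both players play $1$ and $2$ with probability $1/2$ each at $q_{\mathsf{in}}$. From $q_1$, let them follow the equilibrium of Lemma~\ref{lem:simulation}. In snowball states, let them play uniformly.

Player $i$ gets $T_i(1/2)$. Action $2$ yields this amount. Action $1$ yields at most this amount, whatever she does next, because she cannot get more than $1/2$ from $q_1$. By \eqref{eq:pm} and Lemma~\ref{lem:snow}, the actions $\pm$ yield at most $T_i(1/2)-1/2$. So the profile is a Nash equilibrium.

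\emph{Assume that there is a Nash equilibrium from $q_{\mathsf{in}}$.} Let $u$ be its payoff and $(x,y)$ its first mixed actions. By Lemma~\ref{lem:snow} and Proposition~\ref{prop:necessary}(2), no snowball state is reached. So $x$ and $y$ are supported on $\{1,2\}$.

Let $v$ be the payoff of the residual after $(1,1)$. The rewards of $\G_\M$ lie in $[-4,4]$ and $\rinf$ is extreme, so $v_\A\leq4$ and $v_\B\geq-4$. Hence, among the actions $1$ and $2$, the unique best reply of Player $\B$ to a pure action is the same action. The unique best reply of Player $\A$ to a pure action is the other action. By Proposition~\ref{prop:necessary}(1), neither $x$ nor $y$ is pure.

In particular, $u_\A=T_\A(y(1))$ and $u_\B=T_\B(x(1))$. Proposition~\ref{prop:necessary}(3), Lemma~\ref{lem:snow} and \eqref{eq:pm} then give
\[
|2y(1)-1|\leq\tfrac1{200},\qquad |2x(1)-1|\leq\tfrac1{200}.
\]
Each player is indifferent between $1$ and $2$, which reads
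\[
v_\A-\tfrac12=\frac{5\,(2y(1)-1)}{y(1)},\qquad v_\B-\tfrac12=\frac{5\,(1-2x(1))}{x(1)} .
\]
As $x(1),y(1)\geq199/400$, we get $|v_i-1/2|\leq10/199<1/18$ for both players. So $v\in[4/9,5/9]^2$.

The cell $(1,1)$ has positive probability, so $v$ is a Nash equilibrium payoff of $\G_\M$ from $q_1$. By Lemma~\ref{lem:simulation}, $\M$ does not halt.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:boolean}}
\label{proof:boolean}
\begin{proof}
A \emph{simulator} of $r\in\Q^2$ is an acyclic deterministic Boolean game, with an initial state, such that:
\begin{itemize}
\item each player $i$ has a strategy that gives her at least $r_i$ against every strategy of her opponent;
\item there is a Nash equilibrium, and every Nash equilibrium has payoff $r$.
\end{itemize}
The states $\top$ and $\bot$ are simulators of $(1,0)$ and $(0,1)$.

\emph{A simulator of $(1/3,1/3)$.} We use a game of Shapley~\cite{Sha64}. The players choose $a,b\in\mathbb{Z}/3\mathbb{Z}$. The play moves to $\top$ if $b=a$, to $\bot$ if $b=a+1$, and to $\dagger$ otherwise. Uniform play gives $1/3$ to each player whatever the other does, so it is an equilibrium.

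In any equilibrium $(x,y)$, Player $\A$ uses only actions that maximize $y$. Player $\B$ uses only actions $a+1$ where $a$ maximizes $x$. Hence $\Supp(x)\subseteq\Supp(y)\subseteq\Supp(x)+1$, so both supports are full. Every action then maximizes both $x$ and $y$, so both are uniform.

\emph{Lotteries.} Suppose that $r$ and $r'$ have simulators, with $r_\A>r'_\A$ and $r_\B<r'_\B$. Let $p=k/N\in(0,1)$. Add a state where the players choose $a,b\in\{0,\dots,N-1\}$. The play moves to the simulator of $r$ if $(a+b)\bmod N<k$, and to that of $r'$ otherwise. We claim that this is a simulator of $\bar r:=pr+(1-p)r'$.

By playing uniformly, either player makes the first move have probability $p$, whatever the other does. So each player can guarantee $\bar r_i$. Uniform play followed by equilibria of the two simulators is an equilibrium. In any equilibrium, Proposition~\ref{prop:necessary}(2) shows that the payoff is $p'r+(1-p')r'$, where $p'$ is the probability of the first move. The guarantee of Player $\A$ gives $p'\geq p$, and that of Player $\B$ gives $p'\leq p$. This proves the claim.

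\emph{All required rewards.} The square $[2/5,9/20]^2$ lies in the interior of the triangle with vertices $(1,0)$, $(0,1)$ and $(1/3,1/3)$. A rational point of this interior is a rational convex combination of $(1,0)$ and a rational point $r'$ strictly between $(1/3,1/3)$ and $(0,1)$. The preferences of the players are opposed between $(1/3,1/3)$ and $(0,1)$, and also between $(1,0)$ and $r'$. So two lotteries give a simulator of the point.

\emph{Substitution.} Replace each terminal state $t$ by a simulator of $r(t)$.

Take a Nash equilibrium of the old game, and extend it by a fixed equilibrium in each simulator. The payoff is unchanged. A deviating player gets at most $r_i(t)$ inside the simulator of $r(t)$. So a profitable deviation in the new game would restrict to one in the old game.

Conversely, take a Nash equilibrium of the new game. By Proposition~\ref{prop:necessary}(2), it yields $r(t)$ after every history of positive probability that enters the simulator of $r(t)$. So its restriction to the old game has the same payoff. A profitable deviation from that restriction could be extended by the guaranteeing strategies in the simulators, and would be profitable in the new game. So the restriction is a Nash equilibrium.
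\end{proof}

\subsection{Proof of Theorem~\ref{thm:det}}
\label{proof:det}
\begin{proof}
All terminal rewards of $\G_\M$ and $\G'_\M$ lie in $[-250,250]^2$. The increasing affine map
\[
\varphi(t):=\frac25+\frac{t+250}{10000}
\]
sends $[-250,250]$ onto $[2/5,9/20]$. It sends $-4250$ to $0$ and $5750$ to $1$. Applying $\varphi$ to all rewards and to $\rinf$ does not change the equilibria of a game, and it applies $\varphi$ to their payoffs.

For item~1, take $\G'_\M$ with $\rinf=(-4250,5750)$, which is extreme. Apply $\varphi$ and then Lemma~\ref{lem:boolean}. We obtain a deterministic reachability--safety game. By Lemma~\ref{lem:entry}, it has a Nash equilibrium from $q_{\mathsf{in}}$ if and only if $\M$ does not halt from $(1,0,0)$.

For item~2, take $\G_\M$ with $\rinf=(-4250,-4250)$, and proceed in the same way. We obtain a deterministic reachability--reachability game. By Lemma~\ref{lem:simulation}, the following are equivalent: $\M$ does not halt from $(1,0,0)$; some equilibrium from $q_1$ has its payoff in $[\varphi(4/9),\varphi(5/9)]^2$; some equilibrium from $q_1$ has payoff $(\varphi(1/2),\varphi(1/2))$.

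Both constructions are computable, so Theorem~\ref{thm:minsky} concludes.
\end{proof}

\section{Complements on Section~\ref{sec:rep}}

\subsection{Proof of Lemma~\ref{lem:sound}}
\label{proof:sound}
\begin{proof}
Consider a Nash equilibrium with payoff $u\in(0,L)^2$ and first mixed actions $(x,y)$. Let $v(a,b)$ be the payoff of the residual after a first round $(a,b)$. Recall that $v_i(a,b)\leq P$, and that $v_\A(a,b)=P$ if and only if $v_\B(a,b)=P$. By Proposition~\ref{prop:necessary}(1), $(x,y)$ is an equilibrium of $g+\lambda v$ with payoff $u$.

A player who always plays the same action $\gamma_k$ never receives a negative payoff. So Proposition~\ref{prop:necessary}(3) gives
\begin{equation}
\label{eq:floor}
u_\A\geq g_\A(a,y)\quad\text{and}\quad u_\B\geq g_\B(x,b)\qquad\text{for all actions } a,b .
\end{equation}

\emph{Each player uses some $\beta_k$.} The action $\down$ yields at most $-\lambda P+\lambda P=0<u_i$, so it is in neither support. If $\Supp(y)$ contained no action $\beta_k$, we would have $g_\A(\up,y)\geq L>u_\A$, contradicting \eqref{eq:floor}. The same argument applies to $x$.

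\emph{Both players stay in one block.} Let $\beta_k\in\Supp(x)$, and let $\eta:=1-y(\alpha_k)-y(\beta_k)$. By Definition~\ref{def:stage}, we have $g_\A(\beta_k,y)+\lambda P=g_\A(\gamma_k,y)-\eta$. Therefore
\[
u_\A=g_\A(\beta_k,y)+\lambda\sum_b y(b)\,v_\A(\beta_k,b)\ \leq\ g_\A(\gamma_k,y)-\eta\ \leq\ u_\A-\eta ,
\]
where the last step is \eqref{eq:floor}. So $\eta=0$ and both inequalities are equalities. This means that:
\begin{itemize}
\item $\Supp(y)\subseteq\{\alpha_k,\beta_k\}$;
\item $v(\beta_k,b)=(P,P)$ for all $b\in\Supp(y)$;
\item $u_\A=g_\A(\gamma_k,y)=d^k_\A+4\,y(\alpha_k)$.
\end{itemize}
Player $\B$ uses some action $\beta_{k'}$, and the first item forces $k'=k$. The symmetric argument then gives $\Supp(x)\subseteq\{\alpha_k,\beta_k\}$, gives $v(a,\beta_k)=(P,P)$ for all $a\in\Supp(x)$, and gives $u_\B=d^k_\B+4\,x(\alpha_k)$.

Hence $u\in R_k$, with positions $\tau_\A=y(\alpha_k)$ and $\tau_\B=x(\alpha_k)$.

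\emph{The next promise.} Assume that $u$ is central. The squares are disjoint, so it is central in this square $R_k$. All four cells of the block then have positive probability, and the three cells other than $(\alpha_k,\alpha_k)$ are followed by $(P,P)$. Each player is indifferent between $\alpha_k$ and $\beta_k$. By \eqref{eq:block},
\[
v_i(\alpha_k,\alpha_k)=e^k_i+f^k_i/\tau_i=F(u)_i .
\]
By Proposition~\ref{prop:necessary}(2), this vector is a Nash equilibrium payoff.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:complete}}
\label{proof:complete}
\begin{proof}
We define a profile with modes $\mathsf{High}$, $\mathsf{Low}$ and $t\in\N$, starting in mode $0$. The modes have values $(P,P)$, $(0,0)$ and $u^t$ respectively, and these values are bounded.
\begin{itemize}
\item In mode $\mathsf{High}$, both players play $\up$. The mode never changes.
\item In mode $\mathsf{Low}$, both players play $\down$. The next mode is $\mathsf{High}$ after $(\down,\down)$, and $\mathsf{Low}$ otherwise.
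\item In mode $t$, let $u^t\in R_k$ have positions $\tau_\A,\tau_\B$. Each player $j$ plays $\alpha_k$ with probability $\tau_i$ and $\beta_k$ with probability $1-\tau_i$. The next mode is $t+1$ after $(\alpha_k,\alpha_k)$. It is $\mathsf{High}$ after the other three cells of the block, and $\mathsf{Low}$ after any other pair.
\end{itemize}

We check that the profile locally enforces these values. An action yields its payoff in $g$ plus $\lambda$ times the value of the next mode.

In mode $\mathsf{High}$, the action $\up$ yields $(1-\lambda)P+\lambda P=P$, and no action yields more.

In mode $\mathsf{Low}$, the action $\down$ yields $-\lambda P+\lambda P=0$. Every other action pays at most $0$ against $\down$, and is followed by the value $0$.

In mode $t$, both $\alpha_k$ and $\beta_k$ yield $u^t_i$ to Player $i$, by \eqref{eq:block} and because $u^{t+1}=F(u^t)$. Every other action is followed by the value $0$, so it yields only its payoff in $g$:
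\begin{itemize}
\item $\gamma_k$ yields $d^k_i+4\tau_i=u^t_i$;
\item $\up$ yields $\tau_iL-3(1-\tau_i)L\leq0$, since $\tau_i\leq3/4$;
\item $\down$ and the actions of the other rules yield at most $0$.
\end{itemize}
As $u^t_i>0$, no action yields more than $u^t_i$.

Viewed as a game with one non-terminal state, $g^\lambda$ stops almost surely under every profile. Proposition~\ref{prop:sufficient} therefore applies after every history. So the profile is subgame perfect, with payoff $u^0$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:rules}}
\label{proof:rules}
\begin{proof}
A \emph{case} consists of a location $\ell<m$ and, for each counter, the information whether it is zero or positive. A case determines the next location $\ell'$ and the changes $\Delta_\A,\Delta_\B\in\{-1,0,1\}$ of the counters. Number the cases by $N=1,\dots,4(m-1)$, and let $L:=50m$.

For a given case, let $o_i:=3$ if counter $i$ is zero, and $o_i:=-2$ if it is positive. The case contributes two rules:
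\[
\begin{array}{l|lll}
 & d_i & e_i & f_i\\ \hline
\text{first rule} & 10\ell+o_i & 10(m+N) & 3/4\\
\text{second rule} & 10(m+N) & 10\ell'+6^{-\Delta_i}\,o_i & 6^{-\Delta_i}\cdot3/4
\end{array}
\]

The sides of the squares of first rules are among the intervals $[10\ell-2,10\ell+2]$ and $[10\ell+3,10\ell+7]$ for $1\leq\ell<m$. These intervals are pairwise disjoint and lie in $(0,10m)$. Distinct cases give distinct pairs of intervals. The sides of the squares of second rules are the intervals $[10(m+N),10(m+N)+4]$, which are pairwise disjoint and lie in $[10m+10,L)$. So we have a rule system.

Let $c=(\ell,n_\A,n_\B)$ and $u\in C(c)$. Both coordinates of $u$ lie in $(10\ell,10\ell+6]$, so $u\in(0,L)^2$. If $\ell=m$, this interval meets no side of any square.

Assume now that $\ell<m$, and consider the case of $c$. If $n_i=0$, then $u_i-10\ell\in[4,6]$. If $n_i>0$, then $u_i-10\ell\in(0,1]$. Either way,
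\[
\tau_i:=\frac{u_i-10\ell-o_i}{4}\in[1/4,3/4].
\]
So $u$ is central for the first rule of the case, and $F(u)_i=10(m+N)+3/(4\tau_i)$.

This point lies in the square of the second rule, with positions $\tau'_i=3/(16\tau_i)\in[1/4,3/4]$. So it is central too. Since $3/(4\tau'_i)=4\tau_i$, we obtain
\[
F(F(u))_i=10\ell'+6^{-\Delta_i}\,(o_i+4\tau_i)=10\ell'+6^{-\Delta_i}\,(u_i-10\ell).
\]
Hence $F(F(u))\in C(\ell',n_\A+\Delta_\A,n_\B+\Delta_\B)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rep}}
\label{proof:rep}
\begin{proof}
Let $\M$ be the fixed machine of Theorem~\ref{thm:minsky}. Let $g$ be the bimatrix game of the rule system given by Lemma~\ref{lem:rules}. Multiplying $g$ by a common denominator only rescales $E$, so we may work with rational payoffs. We measure distances in the maximum norm.

For $n\in\N$, let $u(n):=(10+5\cdot6^{-n},\,15)$. This is the center of $C(1,n,0)$, and that rectangle contains the ball of radius $6^{-n}$ around $u(n)$.

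Suppose that $\M$ does not halt from $(1,n,0)$. By Lemma~\ref{lem:rules}, all iterates of $F$ on $u(n)$ are defined and central. By Lemma~\ref{lem:complete}, $u(n)$ is a subgame-perfect equilibrium payoff, and hence a Nash equilibrium payoff.

Suppose that $\M$ halts from $(1,n,0)$, and that $C(1,n,0)$ contains a Nash equilibrium payoff. Applying Lemma~\ref{lem:sound} twice per instruction, we find a Nash equilibrium payoff in $C(c)$ for every configuration $c$ of the run. For the halting configuration, this payoff lies in $(0,L)^2$ and in no square. This contradicts Lemma~\ref{lem:sound}.

For both choices of $E$, we have thus shown:
\begin{itemize}
\item if $\M$ does not halt from $(1,n,0)$, then $u(n)\in E$;
\item if $\M$ halts from $(1,n,0)$, then $u(n)$ is at distance at least $6^{-n}$ from $E$.
\end{itemize}
This proves that membership in $E$ is $\Pi^0_1$-hard. It also proves item~2, because an approximation of $E$ with $\varepsilon=6^{-n}/3$ would distinguish the two situations.

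It remains to show that membership is in $\Pi^0_1$. Let $\|g\|$ be the largest absolute value of a payoff in $g$, and let $\varepsilon_N:=\lambda^N\|g\|/(1-\lambda)$. Let $\Phi_N(u)$ state that the first $N$ rounds admit a profile whose $N$-round discounted payoff is within $\varepsilon_N$ of $u$, and from which no deviation gains more than $2\varepsilon_N$ in these rounds. In the subgame-perfect case, $\Phi_N(u)$ also requires that, after each history of length $t<N$, no deviation gains more than $2\varepsilon_{N-t}$ in the remaining $N-t$ rounds, discounted from round $t$. For rational $u$, this is a first-order sentence over the reals, so it is decidable~\cite{Tar51}.

If $u\in E$, truncating an equilibrium shows that $\Phi_N(u)$ holds for all $N$. Conversely, suppose that $\Phi_N(u)$ holds for all $N$, and extend the witnesses arbitrarily to profiles of $g^\lambda$. The space of profiles is compact and metrizable in the product topology, and discounted payoffs are continuous on it. Since $\varepsilon_N$ tends to $0$, a limit point of these profiles is an equilibrium of the required kind, with payoff $u$. So $u\in E$ if and only if $\Phi_N(u)$ holds for all $N$.
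\end{proof}

\end{document}
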